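\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\usepackage[margin=1.5in]{geometry}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lag}{\mathcal{L}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\diam}{\operatorname{diam}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\begin{document}

\title[Bounded Hofer distance on Lagrangians]{Boundedness of the Lagrangian Hofer distance near the Euclidean ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\geq 3$ we exhibit smooth strictly convex domains in $\R^{2n}$, arbitrarily $C^\infty$-close to the unit ball, in which almost every small product torus has a Hamiltonian orbit of finite Hofer diameter. The diameter lies between the displacement energy of the torus and twice that number.
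\end{abstract}

\maketitle

\section{Introduction}

For a symplectic manifold $(U,\omega)$, write $\Ham(U)$ for the group of time-one maps of compactly supported Hamiltonians $H:[0,1]\times U\to\R$. Hofer's norm $\|\phi\|$ is the infimum of $\int_0^1(\max H_t-\min H_t)\,dt$ over all $H$ generating $\phi$. A properly embedded Lagrangian $L\subset U$ has an orbit $\Lag(L,U)=\{\phi(L):\phi\in\Ham(U)\}$, which carries the $\Ham(U)$-invariant Lagrangian Hofer distance
$$d(L_1,L_2)=\inf\{\|\phi\| : \phi\in\Ham(U),\ \phi(L_1)=L_2\}.$$

The basic large-scale question about this space is whether it is bounded. It is unbounded for the diameter of the disc, by Khanevsky \cite{Kh}, and for the standard Lagrangian in a Euclidean ball of any dimension, by Seyfaddini \cite{Se}. Further unbounded orbits were found in \cite{Us, Ma, Go, Da, Za}, and recently Polterovich and Shelukhin \cite{PS} settled the case of the equator in the two-sphere. In the other direction, Usher \cite{Us} showed that the orbit of a circle in the plane is bounded. His example depends on the infinite room available outside any compact set, and one might expect that finite volume always forces unboundedness. We show that it does not. To our knowledge, no closed Lagrangian with bounded orbit in a manifold of finite volume was previously known.

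Equip $\C^n$ with the standard symplectic form $\omega_0$, scaled so that the unit disc in $\C$ has area $1$. Let $B$ be the open unit ball and $S$ its boundary. A \emph{Hopf circle} is the intersection of $S$ with a complex line through the origin. Put $\mu(z)=(|z_1|^2,\dots,|z_n|^2)$. For $c\in\R^n_{>0}$, let $T(c)=\mu^{-1}(c)$ be the corresponding product torus and let $\Sigma(c)=c_1+\dots+c_n$. We call $c$ \emph{irrational} if its smallest coordinate $a$ occurs only once and the numbers $c_i-a$ generate a dense subgroup of $\R$. When $n\geq3$, almost every $c$ is irrational.

Let $M$ be $\C^n$ or, more generally, a symplectic manifold in which a neighborhood of $\overline B$ has been symplectically embedded. We say that an open set $U\subset M$ \emph{bulges out of $B$} if
\begin{itemize}
\item $U$ contains $B$ and at least one point of $S$;
\item some Hopf circle has a neighborhood in $S$ which is disjoint from $U$.
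\end{itemize}
For instance, take a smooth function $\beta\geq0$ on $S$ which vanishes near one Hopf circle but not identically, and let
\begin{equation}\label{eq:example}
U_s=B\cup\{z\neq 0 : |z|^2<1+s\,\beta(z/|z|)\},\qquad s>0 .
\end{equation}
These domains bulge out of $B$. They are strictly convex for small $s$, and converge smoothly to $B$ as $s\to0$.

\begin{theo}\label{theo_main}
Let $n\geq3$ and suppose that $U\subset M$ bulges out of $B$. There is $\delta>0$ such that, for every irrational $c$ whose smallest coordinate $a$ satisfies $a<\delta$ and $\Sigma(c)+a<1$,
$$\diam \Lag(T(c),U)\leq 2a .$$
If $M=\C^n$, then also $\diam\Lag(T(c),U)\geq a$.
\end{theo}

Here both the orbit and the distance are taken inside $U$. The Hamiltonians which move the torus may fill all of $U$, bulge included. Since $\omega$ can be rescaled, the theorem applies well beyond the ball: any domain with non-empty smooth boundary, in any symplectic manifold of dimension at least six, acquires such tori once we add to it an arbitrarily small Darboux ball overlapping it in a small cap.

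\begin{remark*}
In the domains \eqref{eq:example}, bounded and unbounded orbits coexist. Suppose that $B\subset U\subset\{|z|^2<R\}$ with $R<\frac{n+1}{n}$. The lower bound of \cite[Theorem 1]{Se} in the larger ball is obtained from arbitrary radial Hamiltonians supported in $\{\frac{nR}{n+1}<|z|^2<R\}$, and we may take these to be supported in $B$. Distances measured in $U$ are at least those measured in the larger ball. Hence $\Lag(\R^n\cap U,U)$ is unbounded.
\end{remark*}

\begin{remark*}
One would most like to know whether a closed Lagrangian in a closed manifold can have a bounded orbit. We do not answer this question, nor the same question for the round ball. Our method cannot reach these cases; see the remark at the end of Section \ref{sec:proof}.
\end{remark*}

\section{Proof of Theorem \ref{theo_main}}\label{sec:proof}

The finite volume of $U$ prevents an open set from leaving every compact subset of $U$. It does not prevent a Lagrangian from doing so. In Section \ref{sec:construction} we will show that the tori $T(c)$ can escape in this way, at a cost which does not depend on how far they go.

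\begin{theo}\label{theo_escape}
Let $n\geq 3$ and suppose that $U$ bulges out of $B$. There is $\delta>0$ with the following property. Let $c$ and $a$ be as in Theorem \ref{theo_main}, and let $L=T(c)$. For every compact set $K\subset U$ there is $L'\in\Lag(L,U)$ such that
\begin{enumerate}
\item\label{it:far} $L'\cap K=\emptyset$;
\item\label{it:cheap} $d(L,L')\leq a$.
\end{enumerate}
\end{theo}

The use of a spare copy of $L$ outside the support of a given diffeomorphism is the idea behind Usher's example \cite{Us}. Our elementary isotopies between product tori are those of Chekanov \cite{Ch96} and Chekanov--Schlenk \cite{CS}, written as symmetric probes \cite{ABM, Br}. It is known that they produce infinitely many disjoint copies of a torus in a ball of dimension at least six; see \cite{Br, BS, BCC}. What we add is that an arbitrarily small bulge lets these copies reach the boundary of the domain, and that their Hofer distance from the original torus remains at most $a$ although the number of elementary steps tends to infinity.

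\begin{proof}[Proof of Theorem \ref{theo_main}]
Let $L=T(c)$ and $\phi\in\Ham(U)$. Apply Theorem \ref{theo_escape} with $K$ the support of $\phi$. Then $\phi(L')=L'$, and the invariance of $d$ gives
$$d(L,\phi(L))\leq d(L,L')+d(\phi(L'),\phi(L))=2\,d(L,L')\leq 2a .$$
As $\Ham(U)$ acts transitively on the orbit by isometries, the diameter is at most $2a$.

Now let $M=\C^n$ and apply Theorem \ref{theo_escape} with $K=L$. Any $\phi$ which takes $L$ to $L'$ displaces $L$. The displacement energy of $T(c)$ in $\C^n$ equals $\min_i c_i$ \cite{Ch96, CS}, so $d(L,L')\geq a$.
\end{proof}

\begin{remark*}
The bulge is necessary for Theorem \ref{theo_escape}: no closed Lagrangian $L\subset B$ can be moved off every compact subset of $B$. To see this, write $B=\C P^n\setminus D$, where $D$ is a hyperplane. The submanifold $D\times S^1$ of $\C P^n\times T^*S^1$ is nowhere coisotropic and has a nowhere vanishing normal field. By \cite{Gu} it is infinitesimally displaceable, so it has neighborhoods of arbitrarily small displacement energy. If $L$ could escape, then $L\times S^1$ would have displacement energy zero. This is impossible for a closed Lagrangian in a tame manifold \cite{Ch98}.
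\end{remark*}

\section{Construction of the Escaping Tori}\label{sec:construction}

We use the convention $dH=\omega(X_H,\cdot)$. In the coordinates $z_m=\sqrt{I_m}\,e^{2\pi \sqrt{-1}\,\theta_m}$ we have $\omega_0=\sum_m dI_m\wedge d\theta_m$.

We will twice need the following observation. A unitary map $A$ is the time-one map of a quadratic Hamiltonian $Q$ which Poisson commutes with $|z|^2$. Multiplying $Q$ by a cut-off function of $|z|^2$, we see that
\begin{equation}\label{eq:unitary}
\parbox{0.85\textwidth}{on any compact subset of a shell $V=\{r_1<|z|^2<r_2\}$, the map $A$ agrees with an element of $\Ham(V)$.}
\end{equation}

\subsection{Symmetric probes}\label{subsec:probes}
Fix $a>0$. Let $P$ be the set of $c\in\R^n$ having one coordinate equal to $a$ and all the others larger than $a$. The $n-1$ positive numbers $c_m-a$ are the \emph{gaps} of $c$.

Take $c\in P$ with $c_i=a$. Choose $j$ and $l$ so that $i,j,l$ are distinct, and choose $k\in\{-1,0,1\}$. With $e_1,\dots,e_n$ the standard basis, put
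$$u=c_j-a,\qquad v=e_i-e_j+ke_l,\qquad c'=c+uv .$$
Thus $c'$ is obtained from $c$ by exchanging the $i$th and $j$th coordinates and adding $ku$ to the $l$th. If $c'\in P$, we call the passage from $c$ to $c'$ a \emph{move}. Its \emph{track} is the compact set $\mu^{-1}(\sigma)$, where
$$\sigma=\{c+tv : -a\leq t\leq a+u\}.$$
We record three properties.
\begin{enumerate}
\item[(A)] The $l$th coordinate is positive on $\sigma$. Indeed, it exceeds $a$ for $0\leq t\leq u$, and it changes by at most $a$ on each of the two remaining pieces.
\item[(B)] $\sigma\cap P=\{c,c'\}$. Indeed, all coordinates exceed $a$ for $0<t<u$, while the $i$th or the $j$th is less than $a$ for $t\notin[0,u]$.
\item[(C)] On the track, $|z|^2\leq\max\{\Sigma(c),\Sigma(c')\}+a$.
\end{enumerate}

\begin{lemma}\label{lem:move}
Let $V$ be an open neighborhood of the track of a move from $c$ to $c'$, and let $\eps>0$. There is a compactly supported Hamiltonian $H:V\to[0,a+\eps]$ whose time-one map takes $T(c)$ to $T(c')$.
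\end{lemma}

\begin{proof}
We may assume that $(i,j,l)=(1,2,3)$. On $\{z_3\neq0\}$ set
$$\zeta=z_1(z_3/|z_3|)^k,\qquad J=I_3-kI_1 .$$
Since $I_1\,d\theta_1+I_3\,d\theta_3=I_1\,d(\theta_1+k\theta_3)+J\,d\theta_3$, the coordinates $(\zeta,z_2;\,J,\theta_3;\,z_4,\dots,z_n)$ identify $\{z_3\neq0\}$ symplectically with the open subset $\{J+k|\zeta|^2>0\}$ of $\C^2\times T^*S^1\times\C^{n-3}$. The map
$$F=(|\zeta|^2+|z_2|^2,\ J,\ I_4,\dots,I_n)$$
is a proper moment map on this product. By (A), the track $N$ is an entire level set of $F$. The map $\pi=[\zeta:z_2]$ is defined near $N$, and it presents a sphere of area $2a+u$ as the symplectic reduction of $N$. The tori $T(c)$ and $T(c')$ are the preimages in $N$ of the boundaries of the discs $D_-=\{I_1\leq a\}$ and $D_+=\{I_2\leq a\}$ in this sphere. These discs are disjoint, and each has area $a$.

Choose $\ell$ with $a<\ell<a+\min\{\eps,u/2\}$. Embed the rectangle $(0,2\ell)\times(0,1)$, with coordinates $(x,y)$, symplectically in the sphere, and take a smooth closed disc $D$ of area $a$ in its left half. The Hamiltonian $\ell y$ translates $D$ in time one to a disc $D'$ in the right half. We cut it off outside the region swept by $D$, keeping its values in $[0,\ell]$. By Moser's theorem, some area-preserving diffeomorphism of the sphere takes $(D,D')$ to $(D_-,D_+)$. Conjugating by it, we obtain a Hamiltonian $G$ on the sphere, with values in $[0,\ell]$, whose time-one map takes $D_-$ to $D_+$.

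Let $H=(\chi\circ F)\,(G\circ\pi)$, where $\chi$ takes values in $[0,1]$, equals $1$ near the point $F(N)$, and is supported in a small neighborhood of that point. Since $F$ is proper, $H$ is then compactly supported in $V$. It Poisson commutes with the components of $F$. Hence its flow preserves $N$, where it covers the flow of $G$.
\end{proof}

\subsection{Chains of moves}
A \emph{chain in $U$} is a finite sequence of consecutive moves whose tracks lie in $U$. By Lemma \ref{lem:move}, the tori at the two ends of a chain lie in the same $\Ham(U)$-orbit. Adding up the costs of the moves would give a bound proportional to the length of the chain. The next lemma shows that only one move has to be paid for.

\begin{lemma}\label{lem:chain}
Suppose that $c$ is joined to $b\neq c$ by a chain in $U$, and let $L=T(c)$. Then $d\big(L,g(T(b))\big)\leq a$ for every $g\in\Ham(U\setminus L)$.
\end{lemma}

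\begin{proof}
Write the chain as $c=c^0,c^1,\dots,c^m=b$. After discarding everything before the last occurrence of $c$, we may assume that $c^s\neq c$ for $s\geq1$. By (B), the track of every move except the first is then disjoint from $L$. Applying Lemma \ref{lem:move} to these moves with $V=U\setminus L$, we obtain $f\in\Ham(U\setminus L)$ with $f(T(c^1))=T(b)$.

Given $\eps>0$, Lemma \ref{lem:move} applied to the first move provides $h\in\Ham(U)$ with $h(L)=T(c^1)$ and $\|h\|\leq a+\eps$. The map $gf$ is the identity on $L$, so
$$(gf)\,h\,(gf)^{-1}(L)=gf(T(c^1))=g(T(b)).$$
Hofer's norm is invariant under conjugation. Therefore $d\big(L,g(T(b))\big)\leq a+\eps$.
\end{proof}

\begin{lemma}\label{lem:euclid}
Let $c\in P$ be irrational with $\Sigma(c)+a<1$, and let $\eps>0$. Then $c$ is joined by a chain in $B$ to an irrational point all of whose gaps are less than $\eps$.
\end{lemma}

\begin{proof}
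If $u<u'$ are two gaps, there is a move with $k=-1$ which replaces $u'$ by $u'-u$ and, up to order, leaves the other gaps unchanged. It preserves the group generated by the gaps and decreases $\Sigma$. By (C), any succession of such moves starting at $c$ is a chain in $B$.

Since $c$ is irrational, two of its gaps have irrational ratio. Repeatedly subtract the smaller of these two from the larger. They never become equal, so the process never stops. The amounts subtracted have a finite sum, so eventually one of the two gaps, say $u$, is less than $\eps$. Now subtract $u$ from each of the other gaps for as long as the result is positive. At the end every gap lies in $(0,u]$.
\end{proof}

\subsection{Spreading the bulge}
Suppose that $U$ bulges out of $B$ and contains the point $p=(0,\dots,0,1)$. The tracks we need will protrude from $B$ along the whole Hopf circle $C$ through $p$. A standard deformation, which leaves the symplectomorphism type of $U$ unchanged, makes room for them.

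On $\{z_n\neq0\}$ use the coordinates
$$r=|z|^2,\qquad \theta=\theta_n\in\R/\Z,\qquad w=e^{-2\pi \sqrt{-1}\,\theta}(z_1,\dots,z_{n-1}).$$
In them, $\omega_0$ is the sum of $dr\wedge d\theta$ and the standard form in $w$. The functions $r$ and $|w|^2=I_1+\dots+I_{n-1}$ are defined on all of $\C^n$, and $C=\{r=1,\ w=0\}$.

\begin{lemma}\label{lem:bulge}
For every sufficiently small $\eta>0$ there are $\tau>0$ and a symplectomorphism $\Theta$ of $M$, supported in $\{|r-1|<3\eta,\ |w|^2<2\eta\}$, such that $\Theta^{-1}(U)$ contains both $B$ and the tube
$$W=\{r<1+\tau,\ |w|^2<\eta\}.$$
\end{lemma}

\begin{proof}
Take $\eta<1/10$ so small that $\{r<1+3\eta\}$ lies in our chart and
$$O=\{|r-1|<3\eta,\ |\theta|<\eta,\ |w|^2<2\eta\}\subset U .$$
Choose a smooth function $\kappa:\R/\Z\to\R$ with $\kappa'(\theta)=-1$ for $\theta\notin(-\eta,\eta)$. Choose cut-off functions $\chi$ and $\rho$ with values in $[0,1]$, such that $\chi=1$ on $[1-2\eta,1+2\eta]$ and has support in $(1-3\eta,1+3\eta)$, while $\rho=1$ on $[0,\eta]$ and has support in $[0,2\eta)$. Put $\tau=\eta/(2\max|\kappa'|)$, so that $\tau\leq\eta/2$. Let $\Theta$ be the time-$\tau$ map of the Hamiltonian
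$$\chi(r)\,\rho(|w|^2)\,\kappa(\theta).$$
Its flow preserves $|w|^2$ and satisfies $\dot r=\chi\rho\kappa'$. In particular, $\Theta$ changes $r$ by at most $\eta/2$.

Let $z\in B\cup W$; we check that $\Theta(z)\in U$. If $r\leq1-\eta$, then $\Theta(z)\in B$. If $|w|^2\geq2\eta$, then $\Theta(z)=z\in B$. In the remaining case the trajectory of $z$ stays in the region where $\chi=1$. Thus $\theta$ is constant along it, and $r$ is replaced by $r+\tau\rho(|w|^2)\kappa'(\theta)$. If $|\theta|<\eta$, it follows that $\Theta(z)\in O$. Otherwise the new value of $r$ is $r-\tau\rho(|w|^2)$. This is less than $1$, because either $r<1$, or else $\rho(|w|^2)=1$ and $r<1+\tau$.
\end{proof}

\subsection{Proof of Theorem \ref{theo_escape}}
We begin with two reductions. First, if the conclusion holds for one element $L$ of an orbit, then it holds for any other element $\phi(L)$: find $L'$ for $L$ and the compact set $\phi^{-1}(K)$, and use $\phi(L')$. Second, by \eqref{eq:unitary}, the orbit of $T(c)$ is unaffected by a unitary change of coordinates. We may therefore assume that $p=(0,\dots,0,1)\in U$.

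Let $C'$ be a Hopf circle having a neighborhood in $S$ disjoint from $U$. It is different from $C$, hence disjoint from $C$. Let $A$ be a unitary map with $A(C)=C'$. Fix $\eta<1/10$ so small that Lemma \ref{lem:bulge} applies and the compact set
$$Z=A\big(\{r=1,\ |w|^2\leq\eta\}\big)$$
is disjoint from both $U$ and $\{|r-1|<3\eta,\ |w|^2<2\eta\}$. Let $\tau$ and $\Theta$ be given by that lemma, and set
$$\delta=\min\{\tau,\ \eta/(2n)\}.$$

Let $c$ be as in the theorem. By Lemma \ref{lem:euclid} and the first reduction, we may assume that all gaps of $c$ are less than $a$. Then $\Sigma(c)<2na<\eta$, so $\Theta$ is the identity on $L=T(c)$. It is also the identity on $Z$. Since $\Theta$ induces an isometry from $\Lag(L,\Theta^{-1}(U))$ to $\Lag(L,U)$, we may replace $U$ by $\Theta^{-1}(U)$ and assume from now on that
$$B\cup W\subset U,\qquad Z\cap U=\emptyset .$$

Let $K\subset U$ be compact. As $\eps$ decreases to $0$, the compact sets
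$$Z_\eps=A\big(\{1-\eps\leq r\leq1,\ |w|^2\leq\eta\}\big)$$
decrease to $Z$. Hence we can fix $0<\eps<a$ with $Z_\eps\cap K=\emptyset$.

Use Lemma \ref{lem:euclid} once more to join $c$, by a chain in $B$, to a point all of whose gaps are less than $\eps$. If its coordinate equal to $a$ is the $n$th, exchange it with another one by a move with $k=0$; by (C), the track of this move lies in $B$. The coordinate equal to $a$ now has an index $i\neq n$. Since $n\geq3$, we can pick $j\notin\{i,n\}$. The $j$th coordinate is $a+u$ with $0<u<\eps$.

Now perform repeatedly the move with $l=n$ and $k=1$ which exchanges the $i$th and $j$th coordinates. Each repetition increases the last coordinate, and hence $\Sigma$, by $u$. Stop at the last point $b$ with $\Sigma(b)<1$, so that
$$1-\eps<\Sigma(b)<1 .$$
On the tracks of these moves, $|w|^2$ is constant and less than $2(n-1)a<\eta$. By (C), we also have $r<1+a<1+\tau$ there. So all these tracks lie in $W$, and we have joined $c$ to $b$ by a chain in $U$.

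The torus $T(b)$ lies in the shell $V=\{1/2<r<1\}$, which is contained in $U\setminus L$; in particular $b\neq c$. By \eqref{eq:unitary}, some $g\in\Ham(V)$ agrees with $A$ on $T(b)$. Put $L'=g(T(b))$. Then $L'=A(T(b))\subset Z_\eps$, which gives Property \eqref{it:far}. Lemma \ref{lem:chain} gives Property \eqref{it:cheap}. \qed

\end{document}
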